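\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
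\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\wh}{\mathfrak{w}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ade}{\mathbb{A}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}
\title[Lifting generic representations]{Lifting generic representations from reductive subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

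\begin{abstract}
Let $\bH$ be a connected reductive subgroup of a semisimple group $\bG$ over a number field, containing no simple factor of $\bG$. We prove that every cuspidal representation of $\bH$ that is generic at almost all places occurs in the restriction of infinitely many cuspidal representations of $\bG$. This solves the reciprocal branching problem for generic representations of all such pairs. Over a $p$-adic field we show that, if $\bG$ is simple and $(\bG,\bH)$ is a quasi-split pair not of Gan--Gross--Prasad type, then for suitable Whittaker data every generic irreducible representation of $H$ is a quotient, with infinite multiplicity, of every generic irreducible representation of $G$ with compatible central character. Both results come from lifting characters of small compact open subgroups, and neither requires a restriction on $p$.
\end{abstract}

\maketitle

\section{Introduction}

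A branching law describes which irreducible representations $\sigma$ of a subgroup $H$ occur in the restriction of a given irreducible representation $\pi$ of $G$. Over a $p$-adic field, occurrence means that $\Hom_H(\pi,\sigma)\neq0$. Over a number field $k$, it means that the period
$$
\Per(\Phi,\varphi)=\int_{\bH(k)\backslash\bH(\Ade)}\Phi(h)\overline{\varphi(h)}\,dh
$$
is nonzero for some $\Phi\in\pi$ and $\varphi\in\sigma$. The \emph{reciprocal branching problem}, formulated by Jiang, Liu and Xu \cite{JLX}, starts instead from $\sigma$ and asks for a representation $\pi$ of a prescribed kind in which $\sigma$ occurs. The basic requirement is that $\pi$ be cuspidal. This cannot always be met: no cusp form on $\GL(2n)$ has a nonzero integral over $\Sp(2n)$ \cite{JR}, and there are many similar examples \cite{AGR}.

The problem has been studied for Bessel periods of classical groups by means of twisted automorphic descent \cite{JLX,JZ}. In that setting it is tied to central values of $L$-functions by the conjectures of Gan, Gross and Prasad \cite{GGP}, and the local multiplicities are at most one (see \cite{AGRS}). For a general pair $\bH\subset\bG$ there is no descent construction and no such $L$-function. Poincar\'e series will produce $\pi$ once one knows a supercuspidal representation of which some $\sigma_v$ is a quotient \cite{PSP}, but finding one is a local form of the same problem.

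We solve the problem for generic $\sigma$, with no restriction on the type of the groups or on the embedding.

\begin{theorem*}[Theorem \ref{th:global}]
Let $\bG\neq1$ be a connected semisimple group over $k$, and let $\bH$ be a connected reductive subgroup containing no nontrivial connected normal subgroup of $\bG$. Let $\sigma$ be a cuspidal representation of $\bH(\Ade)$ that is generic at almost all places. Then there are infinitely many cuspidal representations $\pi$ of $\bG(\Ade)$ such that $\Per$ is nonzero on $\pi\times\sigma$.
\end{theorem*}

The hypothesis holds for every globally generic $\sigma$. It is therefore automatic when $\bH$ is a product of general linear groups and tori.

For most pairs the local problem has a much stronger answer. Let $\delta(\bG,\bH)$ be the least number of positive weights on $\fg/\fh$ of a cocharacter of $\bH$ that is not central in $\bG$. If $\fg$ is absolutely simple and $\fh\ne\fg$, we show that $\delta(\bG,\bH)\geq2$ except for the Gan--Gross--Prasad pairs $(\mathfrak{sl}_{n+1},\mathfrak{gl}_n)$ and $(\mathfrak{so}_{n+1},\mathfrak{so}_n)$ (Proposition~\ref{P:GGP}).

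\begin{theorem*}[Theorem \ref{th:local}]
Let $\bH\subset\bG$ be quasi-split connected reductive groups over a $p$-adic field, with $\bG$ not a torus and $\delta(\bG,\bH)\geq2$. There exist Whittaker data $\wh$ for $G$ and $\wh'$ for $H$ such that
$$\dim\Hom_H(\pi,\sigma)=\infty$$
for every irreducible $\wh$-generic $\pi$ and every irreducible $\wh'$-generic $\sigma$ whose central characters agree on $H\cap Z(G)$.
\end{theorem*}

No temperedness or unitarity is assumed. For adjoint groups and general linear groups the Whittaker datum is unique, so the theorem covers all generic representations. In contrast, the occurrence of generic representations for the Gan--Gross--Prasad pairs depends on root numbers.

Both proofs are based on the same lifting procedure. A generic representation $\sigma$ contains the characters of small compact open subgroups of $H$ that are realized by large multiples of a regular nilpotent element $e\in\fh$. Any $X\in\fg$ projecting to $e$ realizes an extension of these characters to compact open subgroups of $G$. The difficulty lies in choosing $X$, since the obvious choice $X=e$ gives no control over the representations containing the extension.

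We construct two better lifts, both from a count of the dimensions of Springer fibres (Proposition~\ref{P:position}). The first is elliptic (Proposition~\ref{P:elliptic}), so that the extended character occurs only in supercuspidal representations. The second exists when $\delta(\bG,\bH)\geq2$. It is regular nilpotent and stable under $H$ (Proposition~\ref{P:nilpotent}). The extended character then occurs in every $\wh$-generic $\pi$, and yields a compactly induced quotient of $\pi|_H$ in which the multiplicity of $\sigma$ can be computed exactly. Figure~\ref{fig:plan} records how these steps fit together.

\begin{figure}[!htbp]
\centering
\begin{tikzcd}[column sep=-2.5em,row sep=1.6em]
\text{Theorem \ref{th:global}} & & \text{Theorem \ref{th:local}}\\
\text{Supercuspidals (Prop.~\ref{P:supercuspidal})}\arrow{u}{\text{Prop.~\ref{P:poincare}}} & & \text{Multiplicities (Prop.~\ref{P:multiplicity})}\arrow{u}\\
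\text{Elliptic lift (Prop.~\ref{P:elliptic})}\arrow{u} & & \text{Nilpotent lift (Prop.~\ref{P:nilpotent})}\arrow{u}\\
& \text{General position (Prop.~\ref{P:position})}\arrow{ul}\arrow{ur} &
\end{tikzcd}
\caption{\label{fig:plan}Structure of the proofs.}
\end{figure}

Several of the ideas have antecedents. The calculus of characters and cosets is Howe's \cite{Howe}. Elliptic elements were used by Beuzart-Plessis to prove the existence of supercuspidal representations \cite{BP1}. The role of stability in branching problems was brought out by Nelson and Venkatesh for the Gan--Gross--Prasad pairs \cite{NV}. The covering space and the rank-one analysis in Proposition~\ref{P:elliptic} follow Knop's theory of the little Weyl group \cite{Knop1,Knop2}.

Section~\ref{sec:prelims} collects what we need about characters, local character expansions and stability. The two lifts of $e$ are constructed in Section~\ref{sec:elements}, which also determines the pairs with $\delta(\bG,\bH)=1$. Section~\ref{sec:reps} contains the proofs of the two theorems, and closes with a comparison with related results.

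\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and conventions}

Throughout, $k$ is a number field with adele ring $\Ade$, and $F$ is a finite extension of $\mathbb{Q}_p$ with ring of integers $\fo$, uniformizer $\varpi$ and residue field of order $q$. We fix a character $\psi$ of $F$ of conductor $\fo$. Representations of $p$-adic groups are complex and smooth. Cuspidal representations are irreducible, have unitary central character, and are identified with their spaces of smooth vectors.

Let $\bH\subset\bG$ be connected reductive groups over $k$, $F$ or $\CC$, and set $\bZ=\bH\cap Z(\bG)$. We write $G,H,Z$ for the groups of rational points and $\fg,\fh,\fz$ for the Lie algebras. Fix an embedding of $\bG$ in a general linear group and put $\langle X,Y\rangle=\tr(XY)$. In characteristic zero, such a trace form is nondegenerate on the Lie algebra of every reductive subgroup. Thus $\fg=\fh\oplus\fq$ with $\fq=\fh^\perp$, and we denote by $\pr:\fg\to\fh$ the projection. We call $X$ a \emph{lift} of $\pr X$.

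A cocharacter $\lambda$ of $\bH$ is \emph{noncentral} if its image is not contained in $Z(\bG)$. We write $\fp(\lambda)$ for the parabolic subalgebra of $\fg$ on which $\lambda$ has nonnegative weights, and $d\lambda\in\fh$ for its derivative. For $y\in\fh$ set
$$
\delta(y)=\tfrac12\operatorname{rank}(\ad y|_\fq)=\tfrac12(\dim\bG\cdot y-\dim\bH\cdot y).
$$
This is an integer, because adjoint orbits have even dimension. Since $\fq$ is self-dual, $\delta(d\lambda)$ is the number of positive weights of $\lambda$ on $\fq$, counted with multiplicity.

\begin{definition}
Let $\delta(\bG,\bH)$ be the infimum of $\delta(d\lambda)$ over all noncentral cocharacters $\lambda$ of $\bH$ defined over the algebraic closure.
\end{definition}

This number depends only on the image of $\bH$ in the adjoint group $\bG_{\ad}$.

\begin{lemma}\label{L:delta}
We have $\delta(\bG,\bH)\geq1$ if and only if $\fh$ contains no simple ideal of $\fg$. In this case $\delta(y)\geq1$ for every nonzero nilpotent $y\in\fh$.
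\end{lemma}

\begin{proof}
The kernel of the action of $\fh$ on $\fq$ is an ideal of $\fg$. Conversely, an ideal $\mathfrak{i}\subset\fh$ of $\fg$ satisfies $[\mathfrak{i},\fq]\subset\fh\cap\fq=0$. So this kernel is the largest ideal of $\fg$ contained in $\fh$. Either it is central, or it contains a simple ideal and hence, over the algebraic closure, a coroot.
\end{proof}

\subsection{Realizing characters by cosets}

For the rest of Section~\ref{sec:prelims} the ground field is $F$. The matrix exponential is defined and $G$-equivariant on a $G$-invariant neighbourhood of $0$ in $\fg$. We choose Haar measures so that it preserves measure near $0$, and likewise for $H$. For a lattice $M\subset\fg$ put $M^*=\{x\in\fg:\psi(\langle M,x\rangle)=1\}$.

\begin{definition}
A coset $\cU=Y+M$ \emph{realizes a character} if $K_\cU=\exp M^*$ is a compact open subgroup of $G$ and $\chi_\cU(\exp x)=\psi(\langle Y,x\rangle)$ defines a character of $K_\cU$. We then write $p_\cU$ for the projection onto the $\chi_\cU$-isotypic subspace of any representation of $G$.
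\end{definition}

\begin{lemma}\label{L:cosets}
\begin{enumerate}
\item Let $\cU=X+L$ be any lattice coset. If $t\in F^\times$ and $|t|$ is large, then $t\cU$ realizes a character, and its restriction to $K_{t\cU}\cap H$ is the character realized by the coset $t\pr\cU\subset\fh$.
\item Let $\cU,\cU'$ realize characters, let $\pi$ be a representation of $G$ and let $g\in G$. If $p_\cU\pi(g)p_{\cU'}\neq0$, then $\cU\cap\Ad(g)\cU'\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $x,x'\in t^{-1}L^*$ we have $\log(e^xe^{x'})=x+x'+O(|t|^{-2})$, which gives the first assertion. For large $|t|$ we have $K_{t\cU}\cap H=\exp((tL)^*\cap\fh)$, and $(tL)^*\cap\fh$ is the dual of $t\pr L$ in $\fh$.

(2) Write $\cU=Y+M$ and $\cU'=Y'+M'$. The characters $\chi_\cU$ and ${}^g\chi_{\cU'}$ must agree on $\exp(M^*\cap\Ad(g)M'^*)$. Taking duals gives $Y-\Ad(g)Y'\in M+\Ad(g)M'$.
\end{proof}

Every vector in a representation of $G$ is fixed by $p_M$ for some large lattice $M$.

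\subsection{Local character expansions and genericity}

Each of the finitely many nilpotent $G$-orbits $\cO\subset\fg$ carries an invariant measure $\mu_\cO$. It is given by a nowhere vanishing analytic volume form on $\cO$, and is finite on compact subsets of $\fg$. For $t\in F^{\times2}$ we have $t\cO=\cO$ and $\mu_\cO(tA)=|t|^{\dim\cO/2}\mu_\cO(A)$.

Let $\pi$ be irreducible. By \cite[Theorem 16.2]{HC}, there are constants $c_\cO(\pi)$ such that
\begin{equation}\label{E:LCE}
\tr\pi(f)=\sum_\cO c_\cO(\pi)\int_\cO\hat f\,d\mu_\cO,\qquad \hat f(X)=\int f(\exp x)\psi(\langle X,x\rangle)\,dx,
\end{equation}
for all $f\in C_c^\infty(G)$ supported in a neighbourhood of $1$ depending on $\pi$. In particular, for any lattice coset $\cU$ and all large $|t|$,
\begin{equation}\label{E:mult}
\dim p_{t\cU}\pi=\sum_\cO c_\cO(\pi)\,\mu_\cO(t\cU).
\end{equation}

We say that $\cO$ is a \emph{leading orbit} of $\pi$ if $c_\cO(\pi)\neq0$ and $\cO$ is not contained in the closure of another orbit with nonzero coefficient. Each point of a leading orbit has a neighbourhood that meets no other orbit with nonzero coefficient.

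Suppose $\bG$ is quasi-split and $E\in\fg$ is regular nilpotent, with orbit $\cO$. Complete $E$ to an $\mathfrak{sl}_2$-triple, and let $U$ be the maximal unipotent subgroup whose Lie algebra contains the opposite nilpotent element. Then $u\mapsto\psi(\langle E,\log u\rangle)$ is a nondegenerate character of $U$, and we denote the resulting Whittaker datum by $\wh_E$. The group $\bG_{\ad}(F)$ permutes the Whittaker data transitively. By theorems of Rodier \cite{Rodier}, M\oe glin and Waldspurger \cite[I.17]{MW87} and, for $p=2$, Varma \cite{Varma},
\begin{equation}\label{E:Rodier}
\pi\text{ is $\wh_E$-generic}\iff c_\cO(\pi)\neq0.
\end{equation}
Being regular, $\cO$ is then a leading orbit of $\pi$.

We also record a known fact about spherical representations. For a split group over $\fo$, call a Whittaker datum \emph{unramified} if it is represented by a maximal unipotent subgroup over $\fo$ and a character of conductor $\fo$ on each simple root subgroup.

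\begin{lemma}\label{L:unramified}
Let $\bH$ be split reductive over $\fo$. An irreducible generic representation $\sigma$ of $H$ with a nonzero $\bH(\fo)$-fixed vector is generic for every unramified Whittaker datum.
\end{lemma}

\begin{proof}
Embed $\bH$ in a split group $\tilde\bH$ over $\fo$ with the same derived group and with centre a split torus, so that $\tilde H$ has a unique Whittaker datum. Realize $\sigma$ as the spherical subquotient of an unramified principal series. This principal series extends to an unramified principal series of $\tilde H$, with spherical subquotient $\tilde\sigma$. The restriction $\tilde\sigma|_H$ is a finite direct sum of irreducible representations, and the spherical vector $u$ generates a summand isomorphic to $\sigma$. Hence $\tilde\sigma$ is generic, and so has a nonzero Whittaker functional $\ell$ for the given unramified character. By the Casselman--Shalika formula \cite[Theorem 5.4]{CS}, the function $h\mapsto\ell(\tilde\sigma(h)u)$ is $\ell(u)$ times an explicit function. Since $u$ generates $\tilde\sigma$, it follows that $\ell(u)\neq0$, so $\ell$ is nonzero on $\sigma$.
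\end{proof}

\subsection{Stable elements}

\begin{definition}
An element of $\fg$ is \emph{$H$-stable} if it lies in $\fp(\lambda)$ for no noncentral cocharacter $\lambda$ of $\bH$ defined over $F$.
\end{definition}

When $\bG$ is semisimple, we call $X\in\fg$ \emph{elliptic} if it is regular semisimple and its centralizer is anisotropic. Such an $X$ is $G$-stable, since a proper parabolic $F$-subgroup contains no anisotropic maximal torus.

\begin{lemma}\label{L:proper}
The $H$-stable elements form an open subset of $\fg$. If $\cU$ is a compact set of $H$-stable elements and $\Omega\subset\fg$ is compact, then $\{h\in H:\Ad(h)\cU\cap\Omega\neq\emptyset\}$ is compact modulo $Z$.
\end{lemma}

\begin{proof}
Let $\mathbf{A}$ be a maximal split torus of $\bH$. As $\lambda$ ranges over $X_*(\mathbf{A})$ only finitely many $\fp(\lambda)$ occur, and each is preserved by a cocompact subgroup of $H$. Hence the unstable elements form a closed set.

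The set in the second assertion is closed. Suppose it is not compact modulo $Z$. Then there are $h_n\to\infty$ modulo $Z$ and $X_n\in\cU$ with $\Ad(h_n)X_n$ bounded. By the Cartan decomposition, $h_n=k_na_nk_n'$ with $a_n\in A$ and $k_n,k_n'$ in a compact subset of $H$. After passing to a subsequence, $Y_n=\Ad(k'_n)X_n$ converges to an $H$-stable element $Y$, while $\Ad(a_n)Y_n$ remains bounded.

Define $\nu_n\in X_*(\mathbf{A})$ by $\mathrm{val}\,\mu(a_n)=\mu(\nu_n)$ for all $\mu\in X^*(\mathbf{A})$. The $\nu_n$ are unbounded in $\mathfrak{a}=X_*(\mathbf{A})_{\mathbb{R}}/X_*(\mathbf{A}\cap\bZ)_{\mathbb{R}}$, but $\mu(\nu_n)$ is bounded below for each weight $\mu$ occurring in $Y$. Any limit of the directions of the $\nu_n$ is therefore a nonzero point of the rational polyhedral cone in $\mathfrak{a}$ on which all these weights are nonnegative. This cone must then contain a noncentral cocharacter $\lambda$. Thus $Y\in\fp(\lambda)$, a contradiction.
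\end{proof}

\section{Lifting regular nilpotent elements}\label{sec:elements}

In this section we construct stable lifts of regular nilpotent elements $e\in\fh$. Two examples indicate what can be expected.

\begin{example}\label{Eg:companion}
Let $\bH\cong\GL(n)$ be a Levi subgroup of $\bG=\SL(n+1)$. The matrix $X=\sum_{i=1}^nE_{i,i+1}+\varpi E_{n+1,1}$ has characteristic polynomial $T^{n+1}-\varpi$, so it is elliptic, and $\pr X$ is a Jordan block of size $n$. Other nilpotent elements need not have elliptic lifts. For $\Sp(2n)\subset\SL(2n)$, the characteristic polynomial of every lift of $0$ is a square.
\end{example}

\begin{example}\label{Eg:SL2}
Let $\bH=\SL(2)$ be embedded diagonally in $\bG=\SL(2)\times\SL(2)$, so that $\delta(\bG,\bH)=1$. If $E_1$, $E_2$ and $E_1+E_2$ are nilpotent, then $\tr(E_1E_2)=0$, so $E_1$ and $E_2$ lie in a common Borel subalgebra. Hence no nilpotent lift of $e$ is $H$-stable.
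\end{example}

\subsection{Borel subalgebras in general position}

We work over $\CC$. Let $\cB_G$ and $\cB_H$ be the varieties of Borel subalgebras of $\fg$ and $\fh$, and put $N=\dim\cB_G+\dim\cB_H$. For $\fb\in\cB_G$ and a simple root $\alpha$ of $\bG$, let $\fb_\alpha\supset\fb$ be the corresponding parabolic subalgebra of dimension $\dim\fb+1$. Define $\fs_\beta\supset\fs$ in the same way for $\fs\in\cB_H$ and a simple root $\beta$ of $\bH$.

\begin{lemma}\label{L:count}
Let $\cX$ be the product of a conjugacy class of parabolic subalgebras of $\fg$ and one of $\fh$. For $y\in\fh$ semisimple or nilpotent, let $\cX^y=\{(\fp,\fr)\in\cX:y\in\fp\cap\fr\}$. Then
$$\dim\bH\cdot\cX^y\leq N-\delta(y),$$
and the inequality is strict if $y$ is nilpotent and nonzero.
\end{lemma}

\begin{proof}
The variety $\cB_G^y$ of Borel subalgebras containing $y$ has dimension $\dim\cB_G-\frac12\dim\bG\cdot y$. For nilpotent $y$ this is the formula of Steinberg and Spaltenstein \cite[\S3.3]{CG}. For semisimple $y$ it holds because $\cB_G^y$ is a union of flag varieties of the centralizer. Each element of a parabolic subalgebra lies in one of its Borel subalgebras, so $\cB_G^y\times\cB_H^y$ surjects onto $\cX^y$. Therefore
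$$\dim\cX^y\leq N-\tfrac12(\dim\bG\cdot y+\dim\bH\cdot y)=N-\delta(y)-\dim\bH\cdot y.$$
Now $\cX^y$ is preserved by the stabilizer in $\bH$ of the line $\CC y$. This stabilizer has codimension at most $\dim\bH\cdot y$. If $y\neq0$ is nilpotent, then $y$ is conjugate to its nonzero multiples, and the codimension is $\dim\bH\cdot y-1$.
\end{proof}

\begin{proposition}\label{P:position}
Suppose $\delta(\bG,\bH)\geq1$ and fix $\fs\in\cB_H$. For all $\fb$ in a dense open subset of $\cB_G$, and all simple roots $\alpha$ and $\beta$, the following hold:
\begin{enumerate}
\item $\fb\cap\fs=\fz$;
\item $\fb_\alpha\cap\fs$ contains no nonzero nilpotent element;
\item if $\delta(\bG,\bH)\geq2$, then $\fb_\alpha\cap\fs=\fz$ and $\fb\cap\fs_\beta=\fz$;
\item $\fb\not\subset\fp(\lambda)$ for every noncentral cocharacter $\lambda$ of $\bH$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conditions are $\bH$-invariant, so it suffices to prove them on a dense open subset of $\cB_G\times\cB_H$. Let $\cX$ be the variety of pairs $(\fb,\fs)$, of pairs $(\fb_\alpha,\fs)$, or of pairs $(\fb,\fs_\beta)$. Its dimension is $N$, $N-1$ or $N-1$, respectively.

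For $y\neq0$ nilpotent, Lemmas~\ref{L:delta} and \ref{L:count} give $\dim\bH\cdot\cX^y\leq N-2$. There are finitely many nilpotent orbits, so for general $(\fp,\fr)\in\cX$ the intersection $\fp\cap\fr$ has no nonzero nilpotent element. This proves (2).

Such an intersection is the Lie algebra of a torus containing $\bZ^\circ$. If it differs from $\fz$, then $(\fp,\fr)\in\cX^{d\lambda}$ for some noncentral $\lambda$. There are countably many conjugacy classes of such $\lambda$, and $\dim\bH\cdot\cX^{d\lambda}\leq N-\delta(\bG,\bH)$. In the situations of (1) and (3) this is less than $\dim\cX$. As $\CC$ is uncountable, $\fp\cap\fr=\fz$ at some point of $\cX$, and hence on a dense open set by semicontinuity.

For (4), let $\fg_{>0}$ and $\fh_{>0}$ be the sums of the positive weight spaces of $\lambda$. The Borel subalgebras of $\fp(\lambda)$ form a subvariety of $\cB_G$ of codimension $\dim\fg_{>0}$. It is preserved by a parabolic subgroup of $\bH$ of codimension $\dim\fh_{>0}$. The union of its $\bH$-translates thus has codimension at least $\delta(d\lambda)\geq1$. Finally, there are only finitely many $\fp(\lambda)$ up to $\bH$-conjugacy.
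\end{proof}

We apply this over $k$ or $F$ by embedding the field in $\CC$.

\subsection{Elliptic lifts}

\begin{proposition}\label{P:elliptic}
Let $\bH\subset\bG$ be defined over $k$, with $\bG$ semisimple and $\delta(\bG,\bH)\geq1$. Let $k'/k$ be a finite extension splitting both groups. Then there exists $X\in\fg\otimes k'$ such that $\pr X$ is regular nilpotent in $\fh\otimes k'$ and $X$ is elliptic over $k'_w$ for infinitely many finite places $w$ of $k'$ of local degree one over $k$.
\end{proposition}

\begin{proof}
Fix a Borel subalgebra $\fs$ of $\fh$ over $k'$. Then $\fs^\perp$ is the direct sum of $\fq$ and the nilradical of $\fs$. Let $\cY$ be the open set of regular semisimple elements of $\fs^\perp$, and set
$$\tilde\cY=\{(X,\fb)\in\cY\times\cB_G:X\in\fb\}.$$
The projection $\tilde\cY\to\cY$ is an \'etale torsor under the Weyl group $W$ of $\bG$. The simple reflection $s_\alpha$ sends $(X,\fb)$ to $(X,\fb')$, where $\fb'$ is the other Borel subalgebra of $\fb_\alpha$ containing $X$. We claim that $\tilde\cY$ is nonempty and connected over $\CC$.

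Let $\Omega=\{\fb:\fb\cap\fs=0\}$, which is dense and open by Proposition~\ref{P:position}(1). For $\fb\in\Omega$, with nilradical $\fn=\fb^\perp$, we have $\fn+\fs^\perp=\fg$. Hence $\fb\cap\fs^\perp$ has dimension independent of $\fb\in\Omega$, and surjects onto $\fb/\fn$. The part of $\tilde\cY$ lying over $\Omega$ is therefore a nonempty open subset of a vector bundle over $\Omega$. In particular it lies in a single connected component $\tilde\cY^0$.

Choose $\fb\in\Omega$ satisfying Proposition~\ref{P:position}(2). By the surjectivity just noted, we can choose a regular semisimple $X\in\fb\cap\fs^\perp$ such that $\langle X,d\mu\rangle\neq0$ for every nontrivial cocharacter $\mu$ of its centralizer $\bT$. Indeed, this only requires the image of $X$ in $\fb/\fn$ to avoid countably many hyperplanes.

Write $s_\alpha(X,\fb)=(X,\fb')$ and suppose that $\fb'\cap\fs\neq0$. This algebraic Lie algebra lies in $\fb_\alpha\cap\fs$, so it has no nonzero nilpotent element. It therefore contains $d\lambda$ for a nontrivial cocharacter $\lambda$ of the Borel subgroup with Lie algebra $\fb'$. Inside that Borel subgroup, $\lambda$ is conjugate to a cocharacter $\mu$ of $\bT$, so $d\lambda-d\mu\in\fb'^\perp$. Since $X\in\fb'\cap\fs^\perp$, we obtain
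$$0=\langle X,d\lambda\rangle=\langle X,d\mu\rangle,$$
a contradiction. Thus $\fb'\in\Omega$, and $s_\alpha$ preserves $\tilde\cY^0$. The $s_\alpha$ generate $W$, which permutes the components transitively because $\cY$ is connected. This proves the claim.

The elements of $\cY$ whose projection is regular nilpotent form a nonempty open subset of the affine space $\fs^\perp$. By Hilbert's irreducibility theorem \cite[Chapter 3]{Serre}, this subset has a $k'$-point $X$ such that $\mathrm{Gal}(\bar k/k')$ acts transitively on the Borel subalgebras containing $X$. Since $\bG$ is split over $k'$, the Galois group acts on the cocharacters of the centralizer of $X$ through $W$, and by transitivity its image is all of $W$. By Chebotarev's theorem, the Frobenius at $w$ acts as a Coxeter element for infinitely many unramified places $w$ of degree one. A Coxeter element fixes no nonzero cocharacter, so $X$ is elliptic over $k'_w$.
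\end{proof}

\subsection{Nilpotent lifts}

\begin{proposition}\label{P:nilpotent}
Let $\bH\subset\bG$ be quasi-split over $F$, with $\bG$ not a torus and $\delta(\bG,\bH)\geq2$. Then there is an $H$-stable regular nilpotent element $E\in\fg$ such that $\pr E$ is regular nilpotent in $\fh$ and the stabilizer of $E$ in $\bH$ is $\bZ$. Moreover, $N>\dim\fh-\dim\fz$.
\end{proposition}

\begin{proof}
Fix a Borel subalgebra $\fs$ of $\fh$ over $F$. As $\cB_G(F)$ is Zariski dense, there is a Borel subalgebra $\fb$ over $F$ satisfying the conclusions of Proposition~\ref{P:position}. Consider the $F$-vector space $D=(\fb+\fs)^\perp$. By (1), its dimension is $N-\dim\fh+\dim\fz$.

If $E\in D$, then $E$ lies in the nilradical of $\fb$ and $\pr E$ lies in the nilradical of $\fs$. The element $E$ is regular if and only if it is orthogonal to no $\fb_\alpha$, and $\pr E$ is regular if and only if $E$ is orthogonal to no $\fs_\beta$. Suppose all of $D$ were orthogonal to $\fb_\alpha$. Then $\fb_\alpha\subset\fb+\fs$, so (3) would give $\fb_\alpha=\fb+(\fb_\alpha\cap\fs)=\fb$, which is absurd. The same argument applies to $\fs_\beta$. Since $F$ is infinite, there is $E\in D$ with both $E$ and $e=\pr E$ regular. As $\bG$ is not a torus, $E\neq0$, and the last assertion follows.

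The only Borel subalgebra containing $E$ is $\fb$. Thus $E\in\fp(\lambda)$ implies $\fb\subset\fp(\lambda)$, and $E$ is $H$-stable by (4).

The centralizer of $E$ in $\bG$ is the product of $Z(\bG)$ and a unipotent group with Lie algebra in $\fb$. If $h=zu$ is an element of $\bH$ fixing $E$, then $z,u\in\bH$ by the Jordan decomposition. The nilpotent element $y=\log u\in\fb\cap\fh$ satisfies $[y,e]=\pr[y,E]=0$, so $y\in\fs$. By (1), $y=0$, and hence $h\in\bZ$.
\end{proof}

When $\fg$ is simple, the hypothesis on $\delta$ excludes only two families. The next result is not needed for the proofs of the two theorems, but determines the scope of the local one.

\begin{proposition}\label{P:GGP}
Suppose the ground field is $\CC$, that $\fg$ is simple and that $\fh\neq\fg$. Then $\delta(\bG,\bH)=1$ if $(\fg,\fh)$ is isomorphic to $(\mathfrak{sl}_{n+1},\mathfrak{gl}_n)$ or $(\mathfrak{so}_{n+1},\mathfrak{so}_n)$, and $\delta(\bG,\bH)\geq2$ otherwise.
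\end{proposition}

\begin{proof}
By Lemma~\ref{L:delta} and its proof, $\delta(\bG,\bH)\geq1$ and $\fh$ acts faithfully on $\fq$. In the two listed cases, $\fq$ is $V\oplus V^*$ for $\mathfrak{gl}(V)$ or the standard representation of $\mathfrak{so}_n$, and a coordinate cocharacter has one positive weight.

Conversely, assume $\delta(d\lambda)=1$. View $\fh$ inside $\mathfrak{so}(\fq)=\bigwedge^2\fq$, where $(a\wedge b)c=\langle b,c\rangle a-\langle a,c\rangle b$. A multiple of $d\lambda$ has the form $y=v_+\wedge v_-$, with $v_\pm$ isotropic and $\langle v_+,v_-\rangle=1$. The eigenvalues of $\ad y$ on $\fg$ are $0$ and $\pm1$, and we index eigenspaces accordingly. We have $\fq_{\pm1}=\CC v_\pm$ and $\fh_{\pm1}=v_\pm\wedge A_\pm$ for subspaces $A_\pm\subset\fq_0$, which are preserved by $\fh_0$. The trace form of the representation $\fq$ is nondegenerate on $\fh$, so $A_+$ and $A_-$ are in perfect duality. For $a\in A_+$ and $a'\in A_-$,
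$$[v_+\wedge a,v_-\wedge a']=-a\wedge a'-\langle a,a'\rangle y,$$
so $a\wedge a'\in\fh_0$. Applying it to $b\in A_+$ shows that $\langle a,b\rangle a'\in A_+$. By symmetry, either $A_+=A_-\neq0$ or both spaces are totally isotropic.

Let $\fq'=\CC v_++\CC v_-+A_++A_-$, and let $\fh'$ be the ideal $\CC y+\fh_1+\fh_{-1}+[\fh_1,\fh_{-1}]$ of $\fh$. In the first case $\fh'=\mathfrak{so}(\fq')$. In the second, $\fq'=V\oplus V^*$ with $V=\CC v_+\oplus A_-$, and $\fh'=\mathfrak{gl}(V)$. In both cases $\fh'\oplus\fq'$ is a nondegenerate subspace of $\fg$, and the centralizer of $\fh'$ in $\mathfrak{so}(\fq')$ is the centre of $\fh'$.

Let $z\in(\fh'\oplus\fq')^\perp$. Then $z$ commutes with $\fh'$. Since $\fq'=[\fh',\fq']$, the space $[z,\fq']$ lies in $[\fh',\fg]\subset\fh'\oplus\fq'$. It is also orthogonal to $\fh'$, so it lies in $\fq'$. Hence there is $z'$ in the centre of $\fh'$ such that $z-z'$ centralizes $\fh'\oplus\fq'$. This space contains $\fg_1$ and $\fg_{-1}$, which generate $\fg$ by simplicity. So $z=z'$, which forces $z=0$. We conclude that $\fh=\fh'$ and $\fq=\fq'$.

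The only case in which $\fq$ has a nonzero invariant alternating $3$-form is that of $\mathfrak{so}_3$ acting on $\CC^3$. This does not occur, as no simple Lie algebra has dimension $6$. Therefore $\langle[\fq,\fq],\fq\rangle=0$, and $(\fg,\fh)$ is a symmetric pair. It has rank one, because $\bH$ has orbits of codimension one in $\fq$. By Cartan's classification \cite[Chapter X]{Helgason}, the only such pairs besides the listed ones are $(\mathfrak{sp}_{2n+2},\mathfrak{sp}_{2n}\oplus\mathfrak{sp}_2)$ with $n\geq2$ and $(\mathfrak{f}_4,\mathfrak{so}_9)$. Their isotropy representations are not of the form found above.
\end{proof}

\section{Lifting representations}\label{sec:reps}

We now turn the lifts of Section~\ref{sec:elements} into representations, and prove the following two theorems.

\begin{theorem}\label{th:global}
Let $\bG\neq1$ be a connected semisimple group over $k$, and let $\bH$ be a connected reductive subgroup containing no nontrivial connected normal subgroup of $\bG$. Let $\sigma$ be a cuspidal representation of $\bH(\Ade)$ that is generic at almost all places. Then for each of infinitely many finite places $v$, there are infinitely many pairwise nonisomorphic cuspidal representations $\pi$ of $\bG(\Ade)$, supercuspidal at $v$, such that $\Per$ is nonzero on $\pi\times\sigma$.
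\end{theorem}

\begin{theorem}\label{th:local}
Let $\bH\subset\bG$ be quasi-split connected reductive groups over $F$, with $\bG$ not a torus and $\delta(\bG,\bH)\geq2$. There exist Whittaker data $\wh$ for $G$ and $\wh'$ for $H$ with the following property. If $\pi$ is irreducible and $\wh$-generic, $\sigma$ is irreducible and $\wh'$-generic, and their central characters agree on $Z$, then $\Hom_H(\pi,\sigma)$ is infinite-dimensional.
\end{theorem}

From now on, $t$ always denotes an element of $F^{\times2}$.

\subsection{Lifting to supercuspidal representations}

\begin{proposition}\label{P:supercuspidal}
Let $\bG\neq1$ be semisimple over $F$ and let $\sigma$ be an irreducible representation of $H$. Suppose some element of a leading orbit $\cO'$ of $\sigma$ has an elliptic lift $X$. Then $\Hom_H(\tau,\sigma)\neq0$ for infinitely many irreducible supercuspidal representations $\tau$ of $G$.
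\end{proposition}

\begin{proof}
Choose a lattice coset $\cU\ni X$ consisting of $G$-stable elements that are not nilpotent, and such that $\cO'$ is the only orbit in the expansion of $\sigma$ that meets $\pr\cU$. Let $|t|$ be large, and write $K=K_{t\cU}$ and $\chi=\chi_{t\cU}$. By Lemma~\ref{L:cosets}(1) and \eqref{E:mult}, the character $\chi|_{K\cap H}$ occurs in $\sigma$ with multiplicity $c_{\cO'}(\sigma)\mu_{\cO'}(t\pr\cU)\neq0$. Let $u\neq0$ be an eigenvector. The formula $\phi(h\kappa)=\chi(\kappa)\sigma(h)u$, for $h\in H$ and $\kappa\in K$, defines an element $\phi\in\Ind_H^G\sigma$ supported on $HK$ and fixed by $p_{t\cU}$.

Let $\Pi$ be the representation generated by $\phi$. For any large lattice $M$, Lemma~\ref{L:cosets}(2) shows that $p_M\Pi(g)\phi=0$ unless $\Ad(g)t\cU$ meets $M$. By Lemma~\ref{L:proper}, applied with $H=G$, such $g$ form a compact set. Thus all matrix coefficients of $\Pi$ are compactly supported. A representation with this property is a direct sum of irreducible supercuspidal representations \cite[2.40--2.44]{BZ}. Some summand $\tau$ satisfies $p_{t\cU}\tau\neq0$, and $\Hom_H(\tau,\sigma)\neq0$ by Frobenius reciprocity.

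Since $t\cU$ contains no nilpotent element, \eqref{E:mult} shows that any fixed $\tau$ has $p_{t\cU}\tau=0$ for all large $|t|$. Infinitely many $\tau$ therefore arise as $|t|\to\infty$.
\end{proof}

\subsection{Lifting to cuspidal representations}

Let $\bG$ be semisimple over $k$, and write $[\bG]=\bG(k)\backslash\bG(\Ade)$. We use two standard estimates involving the height functions on $[\bG]$ and $[\bH]$. First, for $f'\in C_c^\infty(\bG(\Ade))$ and $m>0$, right convolution satisfies
$$|R(f')\Phi(g)|\ll_{f',m}\|g\|_{[\bG]}^{-m}\,\|\Phi\|_{L^2}$$
for all $\Phi\in L^2_{\mathrm{cusp}}([\bG])$, and cusp forms are rapidly decreasing \cite[\S I.2]{MW95}. Second, because $\bG/\bH$ is affine, each of $\|\cdot\|_{[\bG]}$ and $\|\cdot\|_{[\bH]}$ is bounded on $[\bH]$ by a constant times a power of the other \cite[Proposition A.1.1]{BP2}. It follows that $\Per$ converges absolutely, and that $\Phi\mapsto\Per(R(f')\Phi,\varphi)$ is continuous on $L^2_{\mathrm{cusp}}([\bG])$.

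The next proposition is proved by the Poincar\'e series method of Prasad and Schulze-Pillot \cite[Theorem 4.1]{PSP}, who treat characters of $\bH(\Ade)$.

\begin{proposition}\label{P:poincare}
Let $\sigma$ be a cuspidal representation of $\bH(\Ade)$ and $v$ a finite place. Let $\tau$ be an irreducible supercuspidal representation of $G_v=\bG(k_v)$ with $\Hom_{H_v}(\tau,\sigma_v)\neq0$. Then there is a cuspidal representation $\pi$ of $\bG(\Ade)$ with $\pi_v\cong\tau$ such that $\Per$ is nonzero on $\pi\times\sigma$.
\end{proposition}

\begin{proof}
Fix invariant inner products on $\tau$ and $\sigma_v$. Choose $\ell\in\Hom_{H_v}(\tau,\sigma_v)$ and vectors $w,u$ with $(\ell w,u)\neq0$. By Schur orthogonality, $w$ is a nonzero multiple of $\int_{G_v}(\tau(g)w,w)\,\tau(g^{-1})w\,dg$, where the integrand is locally constant with compact support. Hence $(\ell w,u)$ is a multiple of
$$
\int_{G_v/H_v}\Big(\ell\tau(g^{-1})w,\ \int_{H_v}\overline{(\tau(gh)w,w)}\,\sigma_v(h)u\,dh\Big)\,dg,
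$$
and the inner integral is nonzero for some $g$. We thus obtain a matrix coefficient $f_v$ of $\tau$, a form $\varphi\in\sigma$ and a point $h_0\in\bH(\Ade)$ such that
$$\int_{H_v}f_v(h)\overline{\varphi(h_0h)}\,dh\neq0.$$
Replacing $f_v$ by a left translate, we may assume that $h_0\in\bH(\Ade^v)$.

Let $f^v\in C_c^\infty(\bG(\Ade^v))$ be nonnegative with $f^v(h_0)>0$. Put $f=f_vf^v$ and $P(g)=\sum_{\gamma\in\bG(k)}f(\gamma g)$. Then $P$ is smooth and compactly supported on $[\bG]$. As $f_v$ is a matrix coefficient of $\tau$, the function $P$ lies in the $\tau$-isotypic part of $L^2_{\mathrm{cusp}}([\bG])$. Unfolding gives
$$\Per(P,\varphi)=\sum_{\gamma\in\bG(k)/\bH(k)}\int_{\bH(\Ade)}f(\gamma h)\overline{\varphi(h)}\,dh.$$
Since $\bG/\bH$ is affine, $(\bG/\bH)(k)$ is discrete and closed in $(\bG/\bH)(\Ade)$, so only finitely many $\gamma$ contribute. Shrink the support of $f^v$ around $h_0$. Then only the trivial coset contributes, and its contribution is nonzero by continuity. Thus $\Per(P,\varphi)\neq0$.

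For $f'$ in an approximate identity, $R(f')P$ tends to $P$ uniformly, with supports in a fixed compact set. Hence $\Per(R(f')P,\varphi)\neq0$ for some $f'$. The continuous functional $\Phi\mapsto\Per(R(f')\Phi,\varphi)$ is then nonzero on some irreducible summand of the $\tau$-isotypic part of $L^2_{\mathrm{cusp}}([\bG])$. The smooth vectors of this summand form the required $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
By Lemma~\ref{L:delta}, we have $\delta(\bG,\bH)\geq1$. Let $k'$ and $X$ be as in Proposition~\ref{P:elliptic}, and set $e=\pr X$. There are infinitely many places $w\mid v$ such that $k'_w=k_v$ and $X$ is elliptic over $k_v$. Discard finitely many of them, so that at those remaining $\sigma_v$ is generic and spherical and the Whittaker datum $\wh_e$ is unramified. The last condition can be arranged because $e$ lies in an $\mathfrak{sl}_2$-triple over $k'$, and its simple root coordinates are units at almost all places.

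By Lemma~\ref{L:unramified} and \eqref{E:Rodier}, the orbit of $e$ is a leading orbit of $\sigma_v$. Proposition~\ref{P:supercuspidal} provides infinitely many supercuspidal $\tau$ with $\Hom_{H_v}(\tau,\sigma_v)\neq0$. We conclude by applying Proposition~\ref{P:poincare} to each of them.
\end{proof}

\subsection{Lifting to a prescribed representation}

We return to the field $F$. When $\pi$ is not supercuspidal, a character shared by $\pi$ and $\sigma$ does not by itself give a map $\pi\to\sigma$. Stability of the lift under $H$ takes the place of cuspidality.

\begin{proposition}\label{P:multiplicity}
Let $\pi$ and $\sigma$ be irreducible representations of $G$ and $H$ whose central characters agree on $Z$, and let $\cO$ and $\cO'$ be leading orbits of $\pi$ and $\sigma$. Suppose there is an $H$-stable $E\in\cO$ with $\pr E\in\cO'$ whose stabilizer in $\bH$ is $\bZ$. Then $\Hom_H(\pi,\sigma)\neq0$. This space is infinite-dimensional if
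$$\tfrac12(\dim\cO+\dim\cO')>\dim\fh-\dim\fz.$$
\end{proposition}

\begin{proof}
Let $\fh^\flat$ be the orthogonal complement of $\fz$ in $\fh$, so that $\ad E$ is injective on $\fh^\flat$. Fix lattices $L_0\subset\fg$ and $\fz_0\subset\fz$, and let $\fc_0$ be the lattice $\{y\in\fh^\flat:[y,E]\in L_0\}$. For a large integer $j$ put
$$L=\varpi^jL_0,\qquad\cU=E+L,\qquad\fc=\varpi^j(\fz_0\oplus\fc_0),\qquad C=\exp\fc.$$
We take $j$ so large that $C$ is a compact open subgroup of $H$, that $\cU$ consists of $H$-stable elements, and that $\cO$ and $\cO'$ are the only orbits in the expansions of $\pi$ and $\sigma$ meeting $\cU$ and $\pr\cU$, respectively. We shall increase $j$ finitely many more times, independently of $t$. We then fix $j$ and let $|t|\to\infty$.

\smallskip
\underline{Step 1: the intertwining set.} Let $J=\{h\in H:\Ad(h)\cU\cap\cU\neq\emptyset\}$. By Lemma~\ref{L:proper}, the sets $J/Z$ are compact. They decrease to the trivial group as $j\to\infty$. So for large $j$, every element of $J$ has the form $z\exp y$ with $z\in Z$ and with $y\in\fh^\flat$ so small that $e^{\ad y}$ and $(e^{\ad y}-1)/\ad y$ are automorphisms of $L_0$. For such $y$, the identity
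$$\Ad(\exp y)E-E=\frac{e^{\ad y}-1}{\ad y}\,[y,E]$$
shows that $\exp y\in J$ if and only if $[y,E]\in L$. Therefore $J=ZC$, and this group preserves both $L$ and $\cU$.

\smallskip
\underline{Step 2: a compactly induced quotient.} Put $p=p_{t\cU}$ and $V=p\pi$, a finite-dimensional space. By Step 1, $\pi(J)$ commutes with $p$, so $J$ acts on $V$. For $w\in\pi$, define $T_w:H\to V$ by $T_w(h)=p\pi(h)w$. Lemmas~\ref{L:cosets}(2) and \ref{L:proper} show that $T_w$ has compact support modulo $Z$. Thus $w\mapsto T_w$ is an $H$-map $\pi\to\cInd_J^HV$. If $w\in V$, then $T_w(1)=w$, and $T_w$ is supported on $J$ by Lemma~\ref{L:cosets}(2). These functions generate $\cInd_J^HV$, so the map is surjective. As $J=ZC$ is open and the central characters agree, we obtain
\begin{equation}\label{E:inject}
\Hom_C(V,\sigma)=\Hom_H(\cInd_J^HV,\sigma)\hookrightarrow\Hom_H(\pi,\sigma).
\end{equation}

\smallskip
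\underline{Step 3: the character of $V$.} We claim that for $y\in\fc$,
\begin{equation}\label{E:charV}
\tr(\pi(e^y)|V)=c_\cO(\pi)\int_{\cO\cap t\cU}\psi(\langle X,y\rangle)\,d\mu_\cO(X).
\end{equation}
Let $\fk=(tL)^*$. The left side is the trace of $\pi(e^{y/2})\,p\,\pi(e^{y/2})=\pi(f_y)$, where $f_y$ is supported on $e^{y/2}\exp(\fk)e^{y/2}$ and
$$f_y(e^{y/2}e^xe^{y/2})=\vol(\fk)^{-1}\psi(-t\langle E,x\rangle),\qquad x\in\fk.$$
The symmetric Campbell--Hausdorff formula reads $\log(e^{y/2}e^xe^{y/2})=y+x+R(x,y)$, where every term of the series $R$ has degree at least $3$ and involves $x$.

Assume $|t|\geq q^{2j}$. Then $y=O(q^{-j})$ and $x=O(q^j|t|^{-1})=O(q^{-j})$, with constants independent of $j$ and $t$. Hence $R(x,y)=O(q^{-j}|t|^{-1})$, and $R(\cdot,y)$ is Lipschitz on $\fk$ with constant $O(q^{-2j})$. For large $j$, it follows that $\psi(t\langle E,R(x,y)\rangle)=1$ and that $x\mapsto x+R(x,y)$ is a bijection of $\fk$. So $f_y$ is supported on $\exp(y+\fk)$, where it is given by $f_y(e^{y+x})=\vol(\fk)^{-1}\psi(-t\langle E,x\rangle)$. Consequently
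$$\hat f_y(X)=\psi(\langle X,y\rangle)\mathbf{1}_{t\cU}(X).$$
For large $j$ the expansion \eqref{E:LCE} applies to $f_y$, and gives \eqref{E:charV}.

\smallskip
\underline{Step 4: the multiplicity.} Let $f\in C_c^\infty(H)$ be supported on $C$ and given there by $f(h)=\vol(C)^{-1}\tr(\pi(h^{-1})|V)$. Then $\dim\Hom_C(V,\sigma)=\tr\sigma(f)$. Let $\fc^*$ be the dual of $\fc$ in $\fh$. By \eqref{E:charV},
$$\hat f(Y)=c_\cO(\pi)\,\mu_\cO\{X\in t\cU:\pr X-Y\in\fc^*\},\qquad Y\in\fh.$$
For large $|t|$ we have $\fc^*\subset t\pr L$, so $\hat f$ is supported in $t\pr\cU$. For large $j$, we may apply \eqref{E:LCE} to $\sigma$ and $f$. After rescaling by $t$, this gives
\begin{equation}\label{E:volume}
\dim\Hom_C(V,\sigma)=c_\cO(\pi)\,c_{\cO'}(\sigma)\,|t|^{(\dim\cO+\dim\cO')/2}\,m(t),
\end{equation}
where
$$m(t)=(\mu_\cO\times\mu_{\cO'})\{(X,Y):X\in\cU,\ \pr X-Y\in t^{-1}\fc^*\}.$$

Nilpotent elements are orthogonal to $\fz$, so $(X,Y)\mapsto\pr X-Y$ maps $\cO\times\cO'$ to $\fh^\flat$. It vanishes at $(E,\pr E)$. It is a submersion at that point, because the orthogonal complement of $\pr[\fg,E]$ in $\fh$ is the centralizer of $E$ in $\fh$, namely $\fz$. Hence $m(t)\gg|t|^{-\dim\fh^\flat}$. The two coefficients in \eqref{E:volume} are nonzero, so
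$$\dim\Hom_C(V,\sigma)\gg|t|^{(\dim\cO+\dim\cO')/2-\dim\fh^\flat}$$
as $|t|\to\infty$. Both assertions now follow from \eqref{E:inject}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
Let $E$ be as in Proposition~\ref{P:nilpotent}, and set $\wh=\wh_E$ and $\wh'=\wh_{\pr E}$. By \eqref{E:Rodier}, the orbits $\cO$ of $E$ and $\cO'$ of $\pr E$ are leading orbits of $\pi$ and $\sigma$. Since they are regular, $\frac12(\dim\cO+\dim\cO')=N>\dim\fh-\dim\fz$. The theorem thus follows from Proposition~\ref{P:multiplicity}.
\end{proof}

\begin{example}
By Proposition~\ref{P:GGP}, Theorem~\ref{th:local} applies to the split pairs $\Sp(2n)\subset\GL(2n)$ and $\SO(n)\subset\GL(n)$ for $n\geq3$, to $\GL(a)\times\GL(b)\subset\GL(a+b)$ for $a,b\geq2$, and to every proper quasi-split connected reductive subgroup of a quasi-split group of type $G_2$, $F_4$ or $E_n$.

It also applies to the diagonal $\bH\subset\bH\times\bH$, provided $\bH$ is quasi-split, is not a torus and has no factor of type $A_1$. Indeed, $\delta(d\lambda)$ is then the dimension of a partial flag variety of $\bH$, which cannot be $1$. For instance, any three generic irreducible representations of a split adjoint simple group of rank at least two admit an infinite-dimensional space of invariant trilinear forms. For $\mathrm{PGL}(2)$, where stable nilpotent lifts do not exist (Example~\ref{Eg:SL2}), this space has dimension $0$ or $1$, and both values occur \cite{Prasad}.
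\end{example}

\begin{remark}
Suppose that, in Theorem~\ref{th:global}, we have $\delta(\bG,\bH)\geq2$. Combining Theorem~\ref{th:local} with Proposition~\ref{P:poincare} shows that genericity at a single place then suffices to produce $\pi$. Namely, let $v$ be a finite place at which both groups are quasi-split and $\sigma_v$ is $\wh'$-generic. Then $\pi_v$ may be prescribed to be any $\wh$-generic supercuspidal representation with compatible central character.
\end{remark}

\subsection{Relations to other results}

For the Gan--Gross--Prasad pairs, Theorem~\ref{th:global} overlaps with what can be obtained from $L$-functions and descent. The constructions of \cite{JLX,JZ} give more in two respects. They allow Bessel periods, which include an integration over a unipotent group, and in the cases treated in \cite{JLX} they control the Arthur parameter of $\pi$. We do not address either refinement. To our knowledge, no general existence theorem was previously available for other pairs.

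Over $\mathbb{R}$, Kobayashi and Oshima \cite{KO} characterize the pairs for which \emph{some} branching multiplicity is infinite. Theorem~\ref{th:local} is of a different nature, since it concerns \emph{every} pair of suitably generic representations. The exceptions in Proposition~\ref{P:GGP} are the pairs that Kr\"amer found to be multiplicity-free for compact groups \cite{Kramer}.

Gourevitch and Sayag \cite{GS} prove, for real spherical pairs, necessary conditions for occurrence in terms of projections of nilpotent orbits. Propositions~\ref{P:supercuspidal} and \ref{P:multiplicity} are $p$-adic sufficient conditions of the same shape. They do not assume genericity, which enters only when we construct the lifts.

Finally, Theorem~\ref{th:local} makes no assertion about other pairs of Whittaker data. For arbitrary generic $\pi$ and $\sigma$ with compatible central characters, it gives infinite multiplicity after conjugating them by suitable elements of $\bG_{\ad}(F)$ and $\bH_{\ad}(F)$. The same kind of conjugation appears in the conjecture of Liu and Prasad \cite{LP} on the characters of unipotent subgroups that occur in a generic representation, and Theorem~\ref{th:local} may be viewed as a counterpart of that statement for reductive subgroups.

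\begin{thebibliography}{AGRS}

\bibitem[AGRS]{AGRS} A.~Aizenbud, D.~Gourevitch, S.~Rallis and G.~Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. (2) \textbf{172} (2010).

\bibitem[AGR]{AGR} A.~Ash, D.~Ginzburg and S.~Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. \textbf{296} (1993).

\bibitem[BZ]{BZ} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976).

\bibitem[BP1]{BP1} R.~Beuzart-Plessis, \emph{A short proof of the existence of supercuspidal representations for all connected reductive $p$-adic groups}, Pacific J. Math. \textbf{282} (2016).

\bibitem[BP2]{BP2} R.~Beuzart-Plessis, \emph{Comparison of local relative characters and the Ichino--Ikeda conjecture for unitary groups}, J. Inst. Math. Jussieu \textbf{20} (2021).

\bibitem[CS]{CS} W.~Casselman and J.~Shalika, \emph{The unramified principal series of $p$-adic groups II: The Whittaker function}, Compositio Math. \textbf{41} (1980).

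\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[GGP]{GGP} W.~T.~Gan, B.~H.~Gross and D.~Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque \textbf{346} (2012).

\bibitem[GS]{GS} D.~Gourevitch and E.~Sayag, \emph{Annihilator varieties of distinguished modules of reductive Lie algebras}, with an appendix by I.~Karshon, arXiv:2001.11746.

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S.~DeBacker and P.~J.~Sally, Jr., University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[He]{Helgason} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[Ho]{Howe} R.~Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. \textbf{73} (1977).

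\bibitem[JR]{JR} H.~Jacquet and S.~Rallis, \emph{Symplectic periods}, J. Reine Angew. Math. \textbf{423} (1992).

\bibitem[JLX]{JLX} D.~Jiang, B.~Liu and B.~Xu, \emph{A reciprocal branching problem for automorphic representations and global Vogan packets}, arXiv:1812.03162.

\bibitem[JZ]{JZ} D.~Jiang and L.~Zhang, \emph{Bessel descents and branching problems}, arXiv:1905.02307.

\bibitem[Kn1]{Knop1} F.~Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. \textbf{99} (1990).

\bibitem[Kn2]{Knop2} F.~Knop, \emph{On the set of orbits for a Borel subgroup}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem[KO]{KO} T.~Kobayashi and T.~Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. \textbf{248} (2013).

\bibitem[Kr]{Kramer} M.~Kr\"amer, \emph{Multiplicity free subgroups of compact connected Lie groups}, Arch. Math. (Basel) \textbf{27} (1976).

\bibitem[LP]{LP} D.~Liu and D.~Prasad, \emph{Restricting representations of finite and $p$-adic reductive groups to unipotent subgroups}, arXiv:2611.39867.

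\bibitem[MW1]{MW87} C.~M\oe glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

\bibitem[MW2]{MW95} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Mathematics 113, Cambridge University Press, 1995.

\bibitem[NV]{NV} P.~D.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem[Pr]{Prasad} D.~Prasad, \emph{Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors}, Compositio Math. \textbf{75} (1990).

\bibitem[PSP]{PSP} D.~Prasad and R.~Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. \textbf{616} (2008).

\bibitem[Ro]{Rodier} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in: Non-commutative harmonic analysis, Lecture Notes in Math. 466, Springer, 1975.

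\bibitem[Se]{Serre} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem[Va]{Varma} S.~Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic $2$}, Math. Z. \textbf{277} (2014).

\end{thebibliography}

\end{document}
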